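\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\JJ}{{\mathbb J}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\bm}{{\bf m}}
\DeclareMathOperator{\dist}{dist}

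\begin{document}

\title[Weighted shifts and hyperinvariant subspaces]{Weighted shifts, universal operator models, and hyperinvariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonzero bilateral weighted shift on $\ell^p(\ZZ)$, $1\leq p<\infty$, has a nontrivial hyperinvariant subspace. This solves the translation invariant subspace problem, with no regularity assumption on the weight. If the shift is invertible, it is reflexive and is triangularized by a chain of hyperinvariant subspaces. The same construction provides zero-free invariant subspaces of index one for every left invertible unilateral weighted shift. By a separate argument, we find an outer function, smooth on the closed disc, which has a zero set of logarithmic capacity zero and is not cyclic for the Dirichlet shift. This disproves the Brown--Shields conjecture.
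\end{abstract}

\maketitle

\section*{Contents}
{\it
\quad Introduction
\begin{enumerate}
\item[1.] Shift spaces and their commutants
\item[2.] A chain of invariant subspaces
\item[3.] Hyperinvariant subspaces and reflexivity of bilateral weighted shifts
\item[4.] Zero-free invariant subspaces for universal models
\item[5.] Cyclic vectors for the Dirichlet model
\end{enumerate}

\quad References
}

\section*{Introduction}

Beurling's theorem and the spectral theorem together describe the invariant subspaces of the two building blocks of the Sz.-Nagy--Foia\c s theory, the unilateral and the bilateral shift. In \cite{Po}, Popescu develops a dilation theory in which the unilateral shift is replaced by a universal model ${\bf W}=(W_1,\ldots,W_n)$ of weighted creation operators. The dilations have the form $(W_i\otimes I)\oplus\pi(W_i)$, where $\pi$ is a representation of $C^*({\bf W})$ which annihilates the compact operators. He also represents each invariant subspace of ${\bf W}$ as the range of a partially isometric multi-analytic operator.

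Such a representation does not say which invariant subspaces exist, and it does not apply to the second summand. Both difficulties are present when $n=1$, the case studied in this paper. The model $W$ is then a unilateral weighted shift, and bilateral weighted shifts occur among the operators $\pi(W)$ as limits of translates of $W$. If the weights of $W$ are unrestricted, every bilateral shift occurs in this way: one strings together longer and longer central segments of its weight sequence. We are led to three classical problems.

The first asks whether every invertible bilateral weighted shift has a nontrivial hyperinvariant subspace (see Shields \cite{Sh}). Equivalently, if translation is bounded in both directions on $\ell^2(\ZZ,\omega)$, must this space have a nontrivial closed translation invariant subspace? Positive answers have been obtained for many classes of weights. We mention the theorem of Wermer \cite{We} for nonquasianalytic growth, the work of Domar \cite{Do} on certain regular weights of odd type and of Atzmon \cite{At2} on even weights, the results of Esterle \cite{Es1} and Esterle--Volberg \cite{EV} on dissymmetric weights, and the dual algebra methods for shifts with thick spectrum \cite{Es2}. To our knowledge, the general case has remained open.

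The second problem goes back to Nikolskii \cite{Ni}. It asks whether every weighted Hardy space on the disc has a nontrivial invariant subspace of index one with no common zeros, that is, a substitute for the subspaces given by singular inner functions. It was solved under regularity or convexity assumptions on the weight (see \cite{Ni}, \cite{At1}, \cite{BHV}), and its relation to the first problem is explored in \cite{EV}.

The third problem concerns the Dirichlet shift, which is the one-variable model of the Dirichlet domain in \cite{Po}. Brown and Shields \cite{BS} showed that a cyclic vector is outer and that its boundary zero set has logarithmic capacity zero, and they conjectured the converse. The conjecture is known to hold for functions continuous on $\overline{\DD}$ whose zero set $E$ is countable (Hedenmalm--Shields \cite{HS}). It also holds for such functions if the $t$-neighborhoods of $E$ satisfy $|E_t|=O(t^\epsilon)$ and $\int_0 dt/|E_t|=\infty$ (El-Fallah--Kellay--Ransford \cite{EKR}).

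We answer the first two questions affirmatively and the third negatively.

In Section 1, we introduce a class of Banach spaces of sequences which contains the weighted $\ell^p$ spaces, and we recall the description of the commutant of the shift.

Section 2 contains the main construction. We start from the chain of ideals $(z-1)^m\cA$ in an algebra $\cA$ of analytic functions and pass to limits in which $m$ may tend to infinity. The difficulty is to show that some limit is neither zero nor the whole space. It is overcome by the resolvent of the number operator $z\,d/dz$. This resolvent is compact and, under a single linear condition, it moves a function one step down the chain. The outcome is Theorem \ref{gap}. Taking limits of invariant subspaces at a threshold index is an idea of Aronszajn and Smith \cite{AS}, who used the compactness of the operator itself. The use of the resolvent was suggested by the Christoffel--Darboux formula for discrete orthogonal polynomials.

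In Section 3, we obtain our main result (see Theorem \ref{main} and Theorem \ref{reflexive}): {\it every invertible bilateral weighted shift on $\ell^p(\ZZ)$, $1\leq p<\infty$, or on $c_0(\ZZ)$ is reflexive, and there is a maximal chain of closed subspaces all of which are hyperinvariant for it.}

In Section 4, the construction is applied to unilateral shifts, where it solves the second problem (see Theorem \ref{zerofree}).

Section 5 is independent of the others and contains the counterexample to the Brown--Shields conjecture (see Theorem \ref{BrownShields}). The zero set can be made null for any prescribed Hausdorff measure. We do not obtain a characterization of the cyclic vectors.

Throughout the paper, subspaces of Banach spaces are closed, and a subspace is {\it hyperinvariant} for $T$ if it is invariant under every bounded operator commuting with $T$.

\section{Shift spaces and their commutants}

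This section fixes the setting and collects some standard consequences of rotation invariance.

Let $\JJ$ be either $\ZZ$ or $\ZZ_+=\{0,1,\ldots\}$. We identify a sequence $x=(x_k)_{k\in\JJ}$ with the formal series $\sum_k x_kz^k$, and we denote by $e_k$ the sequence corresponding to $z^k$. Set
$$
(Sx)_k:=x_{k-1},\qquad (Bx)_k:=x_{k+1},\qquad (\gamma_\lambda x)_k:=\lambda^kx_k,\quad \lambda\in\TT,
$$
where $x_{-1}:=0$ if $\JJ=\ZZ_+$.

\begin{definition}\label{shiftspace}
A Banach space $X$ of complex sequences indexed by $\JJ$ is called a shift space if the following conditions hold.
\begin{enumerate}
\item[(a)] The coordinate functionals are continuous, and the vectors $e_k$ belong to $X$ and span a dense subset.
\item[(b)] Each $\gamma_\lambda$ is an isometry of $X$.
\item[(c)] The operators $S$ and $B$ are bounded on $X$.
\end{enumerate}
If $\JJ=\ZZ$, a subspace invariant under $S$ and $B=S^{-1}$ is called translation invariant.
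\end{definition}

Given positive numbers $\omega_k$, let $\ell^p(\JJ,\omega)$, $1\leq p<\infty$, and $c_0(\JJ,\omega)$ be the spaces of those $x$ for which $(\omega_kx_k)$ is in $\ell^p$ or $c_0$, respectively. They are shift spaces when $\omega_{k+1}/\omega_k$ is bounded and bounded away from zero. A weighted shift $e_k\mapsto w_ke_{k+1}$ on $\ell^p$ or $c_0$ with nonzero weights is isometrically equivalent to $S$ on the weighted space with $\omega_{k+1}/\omega_k=|w_k|$. In particular, the one-variable model associated in \cite{Po} with $g=\sum_k b_kZ^k$ is $S$ on $\ell^2(\ZZ_+,\omega)$, where $\omega_k=b_k^{-1/2}$.

By (a) and (b), the group $\{\gamma_\lambda\}$ is strongly continuous. For a bounded operator $A$ on $X$ and $j\in\ZZ$, define the strong integral
$$
A_j:=\int_\TT\lambda^{-j}\gamma_\lambda A\gamma_\lambda^{-1}\,\frac{|d\lambda|}{2\pi}.
$$
When $\JJ=\ZZ$, we have
\begin{equation}\label{Aj}
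A_je_k=(Ae_k)_{k+j}\,e_{k+j},\qquad k\in\ZZ.
\end{equation}
By Fej\'er's theorem, the Ces\`aro means of $\sum_jA_j$ converge strongly to $A$. These facts do not use (c). The next result is well known for weighted shifts (see \cite{Sh}).

\begin{proposition}\label{commutant}
Let $X$ be a shift space over $\ZZ$. The commutant of $S$ is the strong closure of the Laurent polynomials in $S$. Consequently, a subspace is hyperinvariant for $S$ if and only if it is translation invariant.
\end{proposition}

\begin{proof}
If $AS=SA$, then $(Ae_k)_{k+j}$ does not depend on $k$. By \eqref{Aj}, $A_j$ is a scalar multiple of $S^j$, and the Ces\`aro means are Laurent polynomials in $S$. The other inclusion is clear.
\end{proof}

We shall use the resolvent of the generator of the rotation group. For $t>0$, let
$$
R_tx:=\int_0^\infty te^{-t\theta}\,\gamma_{e^{-i\theta}}x\,d\theta,\qquad\text{so that}\qquad (R_tx)_k=\frac{t}{t+ik}\,x_k.
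$$

\begin{lemma}\label{resolvent}
On any shift space, $R_t$ is a compact contraction, and $R_t\to I$ strongly as $t\to\infty$.
\end{lemma}

\begin{proof}
Being an average of isometries, $R_t$ is a contraction. Since $R_te_k\to e_k$, the strong convergence follows from (a). By periodicity, $R_t=\int_\TT h(\lambda)\gamma_\lambda\,|d\lambda|$ for some $h\in L^1(\TT)$. If $h$ is replaced by a trigonometric polynomial, this integral has finite rank. Approximating $h$ in $L^1(\TT)$, we see that $R_t$ is a norm limit of finite rank operators.
\end{proof}

\section{A chain of invariant subspaces}

In this section, $X$ is an arbitrary shift space over $\JJ$. We construct a totally ordered family of invariant subspaces of $X$ and show that it has no gap of dimension greater than one.

Let $\kappa:=\max\{1,\|S\|,\|B\|\}$ and fix $\rho>\kappa$. Denote by $\cA$ the space of all sequences $u$ indexed by $\JJ$ such that
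$$
\|u\|_\cA:=\sum_k|u_k|\rho^{|k|}<\infty.
$$
The norm of $X$ is written without a subscript. Since $\|e_k\|\leq\kappa^{|k|}\|e_0\|$, we have $\cA\subset X$ and
\begin{equation}\label{embed}
\|u\|\leq\|e_0\|\sum_k|u_k|\kappa^{|k|},\qquad u\in\cA.
\end{equation}
The elements of $\cA$ are holomorphic functions on the annulus $\rho^{-1}<|z|<\rho$, and on the disc $|z|<\rho$ if $\JJ=\ZZ_+$. For $m\geq1$, let $\cI_m$ be the set of all $u\in\cA$ which vanish to order at least $m$ at $z=1$. For $m\leq0$, let $\cI_m:=\cA$. Define
$$
d_{m,N}(x):=\inf_{u\in\cI_m}\left(\|x-u\|+\frac1N\|u\|_\cA\right),\qquad x\in X,\ m\geq0,\ N\in\NN.
$$

\begin{lemma}\label{seminorms}
The following statements hold.
\begin{enumerate}
\item[(i)] Each $d_{m,N}$ is a seminorm on $X$, and $d_{m,N}(x)\leq d_{m+1,N}(x)\leq\|x\|$.
\item[(ii)] $d_{m,N}(Sx)\leq\rho\,d_{m,N}(x)$. If $\JJ=\ZZ$, the same is true with $S^{-1}$ in place of $S$.
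\item[(iii)] $\lim_{N\to\infty}d_{0,N}(x)=0$ for every $x\in X$.
\item[(iv)] $\lim_{m\to\infty}d_{m,N}(x)=\|x\|$ for every $x\in X$ and $N\in\NN$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) holds because the $\cI_m$ are decreasing linear spaces. Multiplication by $z$ preserves $\cI_m$ and has norm at most $\rho$ on both $X$ and $\cA$. So does multiplication by $z^{-1}$ when $\JJ=\ZZ$. This gives (ii). Item (iii) is due to the density of $\cA$ in $X$.

To prove (iv), choose $u^m\in\cI_m$ which attains the infimum to within $1/m$. Then $\|u^m\|_\cA\leq N(\|x\|+1)$, so the functions $u^m$ form a normal family. Any limit function has a zero of infinite order at $1$ and therefore vanishes identically. Hence each coefficient of $u^m$ tends to $0$. Since $\kappa<\rho$, relation \eqref{embed} and dominated convergence show that $\|u^m\|\to0$. Thus $d_{m,N}(x)\geq\|x-u^m\|-1/m\to\|x\|$.
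\end{proof}

Fix a free ultrafilter $\cU$ on $\NN$. To each sequence $\bm=(m_N)_{N\in\NN}$ of nonnegative integers we attach the set
$$
\cM_\bm:=\left\{x\in X:\ \lim_\cU d_{m_N,N}(x)=0\right\}.
$$
By Lemma \ref{seminorms}, this is a closed subspace invariant under $S$, and it is translation invariant if $\JJ=\ZZ$. Given $\bm$ and $\bm'$, one of the sets $\{N:m_N\leq m_N'\}$ and $\{N:m_N'\leq m_N\}$ belongs to $\cU$. Hence the subspaces $\cM_\bm$ are totally ordered by inclusion.

Note that $x\in\cM_\bm$ if and only if there are $u^N\in\cI_{m_N}$ with
\begin{equation}\label{approx}
\lim_\cU\|x-u^N\|=0\quad\text{and}\quad\lim_\cU\frac1N\|u^N\|_\cA=0.
\end{equation}
We call a sequence $(u^N)$ in $\cA$ {\it controlled} if $\sup_N\left(\|u^N\|+\frac1N\|u^N\|_\cA\right)<\infty$. Since $d_{m,N}(x)\leq\|x\|$, the sequence in \eqref{approx} can always be chosen to be controlled.

The next lemma is the key step. It turns bounded sequences in $\cI_{m_N-1}$ into norm convergent sequences in $\cI_{m_N}$.

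\begin{lemma}\label{step}
Let $t>0$, and let $u^N,v^N\in\cI_{m_N-1}$ be two controlled sequences. Then there are scalars $\alpha_N,\beta_N$ with $|\alpha_N|+|\beta_N|=1$ such that
$$
w:=\lim_\cU R_t\left(\alpha_Nu^N+\beta_Nv^N\right)
$$
exists in the norm of $X$ and belongs to $\cM_\bm$.
\end{lemma}

\begin{proof}
The operator $R_t$ maps $\cA$ into itself. Write $y^N:=\alpha_Nu^N+\beta_Nv^N$ and $w^N:=R_ty^N$. The equation $w^N(1)=0$ is a single homogeneous linear condition on $(\alpha_N,\beta_N)$, so it has a solution with $|\alpha_N|+|\beta_N|=1$. Comparing coefficients, we find that
$$
t\,w^N(z)+iz\,(w^N)'(z)=t\,y^N(z).
$$
If $w^N\neq0$, it has a zero of some finite order $j\geq1$ at $1$, and the identity above shows that $y^N$ vanishes there to order exactly $j-1$. Since $y^N\in\cI_{m_N-1}$, we get $j\geq m_N$. Thus $w^N\in\cI_{m_N}$ in all cases.

The sequence $(y^N)$ is bounded in $X$ and $R_t$ is compact, so $w=\lim_\cU w^N$ exists in norm. For any $L\in\NN$, we have
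$$
\|w^N\|_\cA\leq\sum_{|k|\leq L}|y^N_k|\rho^{|k|}+\frac tL\,\|y^N\|_\cA.
$$
The finite sum is bounded independently of $N$, by the continuity of the coordinate functionals on $X$. Therefore
$$
\limsup_{N\to\infty}\frac1N\|w^N\|_\cA\leq\frac tL\,\sup_N\frac1N\|y^N\|_\cA.
$$
As $L$ is arbitrary, $\frac1N\|w^N\|_\cA\to0$. By \eqref{approx}, $w\in\cM_\bm$.
\end{proof}

\begin{theorem}\label{gap}
Let $\cE\subset\cF$ be subspaces of a shift space $X$ such that $\dim\cF/\cE\geq2$. Then there is a sequence $\bm$ for which
$$
\cM_\bm\not\subset\cE\quad\text{and}\quad\cF\not\subset\cM_\bm.
$$
\end{theorem}

\begin{proof}
Choose $x,y\in\cF$ which are linearly independent modulo $\cE$. After multiplying them by a large constant, we may assume that
\begin{equation}\label{far}
\dist(\alpha x+\beta y,\cE)\geq3\quad\text{whenever }|\alpha|+|\beta|=1.
\end{equation}
In particular, $\|x\|\geq3$. By Lemma \ref{seminorms}(iv), for each $N$ there is a least integer $m_N\geq0$ such that
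$$
\max\{d_{m_N,N}(x),\,d_{m_N,N}(y)\}\geq1.
$$
Let $\bm:=(m_N)$. The vectors $x$ and $y$ cannot both belong to $\cM_\bm$, so $\cF\not\subset\cM_\bm$.

By Lemma \ref{seminorms}(iii), $m_N\geq1$ for all but finitely many $N$. For these $N$, the minimality of $m_N$ provides $u^N,v^N\in\cI_{m_N-1}$ with
$$
\|x-u^N\|+\frac1N\|u^N\|_\cA<1\quad\text{and}\quad\|y-v^N\|+\frac1N\|v^N\|_\cA<1.
$$
For the remaining $N$, set $u^N=v^N=0$. Both sequences are controlled.

Using Lemma \ref{resolvent}, fix $t$ so large that $\|R_tx-x\|\leq1$ and $\|R_ty-y\|\leq1$. Let $\alpha_N$, $\beta_N$ and $w\in\cM_\bm$ be given by Lemma \ref{step}, and put $\alpha:=\lim_\cU\alpha_N$ and $\beta:=\lim_\cU\beta_N$. Then $|\alpha|+|\beta|=1$. Since $R_t$ is a contraction,
$$
\|w-(\alpha x+\beta y)\|\leq\|w-R_t(\alpha x+\beta y)\|+\|(R_t-I)(\alpha x+\beta y)\|\leq2.
$$
In view of \eqref{far}, $w\notin\cE$. The proof is complete.
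\end{proof}

\section{Hyperinvariant subspaces and reflexivity of bilateral weighted shifts}

We now take $\JJ=\ZZ$. We first solve the translation invariant subspace problem, and then show that the translation invariant subspaces determine the commutant of the shift.

\begin{theorem}\label{main}
Let $X$ be a shift space over $\ZZ$. Then the following statements hold.
\begin{enumerate}
\item[(i)] $X$ has a translation invariant subspace different from $\{0\}$ and $X$.
\item[(ii)] There is a chain of subspaces of $X$, maximal among all chains of subspaces, each member of which is hyperinvariant for $S$.
\end{enumerate}
\end{theorem}

\begin{proof}
Item (i) is Theorem \ref{gap} with $\cE=\{0\}$ and $\cF=X$.

To prove (ii), use Zorn's lemma to extend the family $\{\cM_\bm\}$ to a chain $\cC$ which is maximal among the chains of translation invariant subspaces. By Proposition \ref{commutant}, its members are hyperinvariant.

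Let $\cL$ be any subspace comparable with every member of $\cC$. Let $\cE$ be the closed span of the members contained in $\cL$, and let $\cF$ be the intersection of the members containing $\cL$. Every member of $\cC$ is contained in $\cE$ or contains $\cF$. Since $\cE$ and $\cF$ are translation invariant, they belong to $\cC$ by maximality. Theorem \ref{gap} shows that $\dim\cF/\cE\leq1$. As $\cE\subset\cL\subset\cF$, we conclude that $\cL\in\cC$.
\end{proof}

\begin{corollary}\label{allshifts}
Every nonzero bilateral weighted shift on $\ell^p(\ZZ)$, $1\leq p<\infty$, or on $c_0(\ZZ)$ has a nontrivial hyperinvariant subspace.
\end{corollary}

\begin{proof}
If some weight is zero, the kernel is such a subspace. Otherwise we may work with $S$ on a weighted space. If $S$ is invertible, Theorem \ref{main} applies.

The remaining case is classical \cite{Sh}. If $S$ is not invertible, no negative power of $S$ is bounded. For $A$ commuting with $S$, relation \eqref{Aj} shows that $A_j$ acts on the vectors $e_k$ as a multiple of $S^j$, so $A_j=0$ for $j<0$. Hence the closed span of $\{e_k:k\geq0\}$ is hyperinvariant.
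\end{proof}

\begin{corollary}
Let $G$ be a nontrivial discrete group, let $1\leq p<\infty$, and let $\omega$ be a positive function on $G$ such that each left translation is bounded on $\ell^p(G,\omega)$. Then $\ell^p(G,\omega)$ has a nontrivial subspace invariant under all left translations.
\end{corollary}

\begin{proof}
Let $H$ be a nontrivial cyclic subgroup. There are a nonzero $x\in\ell^p(H,\omega)$ and a nonzero functional $v$ on $\ell^p(H,\omega)$ which annihilates all the $H$-translates of $x$. This follows from Theorem \ref{main} if $H$ is infinite, and we can take $x$ constant if $H$ is finite. Extend $x$ and $v$ by zero. The translates of $x$ by elements outside $H$ vanish on $H$, so $v$ annihilates all the translates of $x$.
\end{proof}

To prove reflexivity, we need to know that every nontrivial rotation moves the subspaces $\cM_\bm$.

\begin{proposition}\label{rotate}
Let $X$ be a shift space over $\ZZ$, and assume that $\cM:=\cM_\bm$ is different from $\{0\}$ and $X$. Then $\gamma_\lambda\cM\not\subset\cM$ for every $\lambda\in\TT\setminus\{1\}$.
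\end{proposition}

\begin{proof}
Suppose that $\gamma_\lambda\cM\subset\cM$ and $\lambda\neq1$. For $r\in\{0,1\}$, the contractions $\frac1L\sum_{l=0}^{L-1}\lambda^{-rl}\gamma_\lambda^l$ converge strongly to the coordinate projection $P_r$ associated with the set $\{k:\lambda^k=\lambda^r\}$. These two projections leave $\cM$ invariant, commute with $R_1$, and satisfy $P_0P_1=P_1P_0=0$. By translation invariance, no coordinate vanishes identically on $\cM$. Hence $P_0\cM$ and $P_1\cM$ are nonzero closed subspaces of $\cM$.

We claim that one of them is invariant under $R_1$. Otherwise, there are $x\in P_0\cM$ and $y\in P_1\cM$ with $R_1x\notin\cM$ and $R_1y\notin\cM$. Apply Lemma \ref{step} to controlled sequences in $\cI_{m_N}\subset\cI_{m_N-1}$ which approximate $x$ and $y$ as in \eqref{approx}. We obtain $(\alpha,\beta)\neq(0,0)$ such that $\alpha R_1x+\beta R_1y\in\cM$. Applying $P_0$ and $P_1$, we get $\alpha R_1x\in\cM$ and $\beta R_1y\in\cM$, a contradiction.

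Thus $\cM$ contains a nonzero subspace $\cL$ invariant under $R_1$. Since $R_1$ is compact, its resolvent set is connected, so $\cL$ is invariant under the resolvent and under the Riesz projections of $R_1$. The eigenvalues $(1+ik)^{-1}$ are distinct, and the corresponding Riesz projections are the maps $x\mapsto x_ke_k$. Therefore $\cL$ contains some $e_k$. Translation invariance now forces $\cM=X$, contrary to the hypothesis.
\end{proof}

Recall that an operator $T$ is {\it reflexive} if every operator which leaves invariant all the invariant subspaces of $T$ lies in the weak operator closure of the polynomials in $T$.

\begin{theorem}\label{reflexive}
Let $X$ be $\ell^p(\ZZ,\omega)$, $1\leq p<\infty$, or $c_0(\ZZ,\omega)$, and assume that $S$ is bounded and invertible on $X$. Then the following statements hold.
\begin{enumerate}
\item[(i)] A bounded operator on $X$ commutes with $S$ if and only if it leaves invariant every translation invariant subspace.
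\item[(ii)] $S$ is reflexive.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\cR$ be the algebra of all operators which leave invariant every translation invariant subspace. It is strongly closed, and it contains the commutant of $S$ by Proposition \ref{commutant}. The rotations permute the translation invariant subspaces, so $\cR$ is invariant under conjugation by $\gamma_\lambda$.

Let $A\in\cR$ and $j\in\ZZ$. Then $C:=S^{-j}A_j\in\cR$ and, by \eqref{Aj}, $Ce_k=c_ke_k$ for a bounded sequence $(c_k)$. We show that this sequence is constant. The set
$$
J:=\Big\{h\in\ell^1(\ZZ):\ \sum_kc_{k+l}h_k=0\ \text{ for all }l\in\ZZ\Big\}
$$
is a closed translation invariant subspace, hence an ideal, of the convolution algebra $\ell^1(\ZZ)$.

Let $\cM=\cM_\bm$ be nontrivial and let $\lambda\in\TT\setminus\{1\}$. By Proposition \ref{rotate}, there are $x\in\cM$ and a functional $v\in X^*$ annihilating $\cM$ such that $v(\gamma_\lambda x)\neq0$. By H\"older's inequality, $h_k:=x_kv(e_k)$ defines an element of $\ell^1(\ZZ)$. Since $S^{-l}CS^lx\in\cM$ for every $l$, we have $h\in J$. Moreover,
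$$
\sum_kh_k\lambda^k=v(\gamma_\lambda x)\neq0.
$$
Thus the Fourier transforms of the elements of $J$ have no common zero other than possibly $1$. By Wiener's Tauberian theorem and spectral synthesis for points, such a closed ideal contains every $h\in\ell^1(\ZZ)$ with $\sum_kh_k=0$ (see \cite[Chapter 7]{Ru}). Taking $h=e_1-e_0$, we get $c_{l+1}=c_l$ for all $l$.

Consequently, each $A_j$ is a multiple of $S^j$, and $A$ is a strong limit of Laurent polynomials in $S$. This proves (i).

If $A$ leaves invariant all the invariant subspaces of $S$, then $A\in\cR$, and $A$ also preserves the closed span of $\{e_k:k\geq l\}$ for each $l$. By \eqref{Aj}, $A_j=0$ for $j<0$. The Ces\`aro means are then polynomials in $S$, and (ii) follows.
\end{proof}

\section{Zero-free invariant subspaces for universal models}

In this section, $\JJ=\ZZ_+$. We show that the subspaces $\cM_\bm$ behave like the subspaces of $H^2$ generated by singular inner functions.

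Replacing $z$ by a positive multiple of $z$, we may assume that $B$ has spectral radius one. Since $x_k=(B^kx)_0$, the space $X$ then embeds continuously in the space of holomorphic functions on $\DD$. For $\lambda\in\DD$, the operator $Q_\lambda:=B(I-\lambda B)^{-1}$ is bounded on $X$, depends continuously on $\lambda$ in norm, and is given by
$$
(Q_\lambda x)(z)=\frac{x(z)-x(\lambda)}{z-\lambda}.
$$
A subspace $\cM$ has the {\it division property} if $Q_\lambda x\in\cM$ whenever $x\in\cM$, $\lambda\in\DD$ and $x(\lambda)=0$.

\begin{theorem}\label{zerofree}
Let $X$ be a shift space over $\ZZ_+$ on which $B$ has spectral radius one. Then $X$ contains an infinite chain of nonzero proper subspaces $\cM$, invariant under $S$, with the following properties.
\begin{enumerate}
\item[(i)] $\cM$ has the division property.
\item[(ii)] The functions in $\cM$ have no common zero in $\DD$.
\item[(iii)] $\dim\cM/S\cM=1$.
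\end{enumerate}
\end{theorem}

\begin{proof}
There are infinitely many distinct subspaces $\cM_\bm$. Otherwise, after adjoining $\{0\}$ and $X$, we would have a finite chain with a gap of infinite dimension, contradicting Theorem \ref{gap}. It remains to verify (i)--(iii) for a nonzero $\cM=\cM_\bm$.

Let $x\in\cM$ be nonzero, with $x(\lambda)=0$, and take $u^N\in\cI_{m_N}$ as in \eqref{approx}. Along $\cU$, the functions $u^N$ converge to $x$ uniformly on compact subsets of $\DD$. By Hurwitz's theorem, for all $N$ in a set belonging to $\cU$ we can choose a zero $\lambda_N\in\DD$ of $u^N$ in such a way that $\lim_\cU\lambda_N=\lambda$.

Since $B$ has norm $1/\rho$ on $\cA$, the function $Q_{\lambda_N}u^N=u^N/(z-\lambda_N)$ is in $\cA$, with norm at most $(\rho-1)^{-1}\|u^N\|_\cA$. It belongs to $\cI_{m_N}$ because $\lambda_N\neq1$. Finally, $\lim_\cU Q_{\lambda_N}u^N=Q_\lambda x$ in $X$. By \eqref{approx}, $Q_\lambda x\in\cM$, which proves (i).

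Dividing a nonzero element of $\cM$ by a suitable power of $z-\lambda$, we obtain (ii). By (i), $S\cM=\{x\in\cM:x(0)=0\}$, and (iii) follows from (ii).
\end{proof}

The theorem applies, after rescaling, to the one-variable model of any $g=\sum_kb_kZ^k$ for which $b_{k+1}/b_k$ is bounded and bounded away from zero.

\section{Cyclic vectors for the Dirichlet model}

In this last section, we show that inner factors and boundary zero sets do not account for all the invariant subspaces of the Dirichlet shift.

The Dirichlet space $D$ is $\ell^2(\ZZ_+,\omega)$ with $\omega_k^2=k+1$. Its norm is given by $\|f\|^2=\|f\|_{H^2}^2+\cD(f)$, where $\cD(f):=\sum_kk|f_k|^2$. A function $f\in D$ is {\it cyclic} if its polynomial multiples are dense in $D$. Distances on $\TT$ are measured by arc length, and $A^\infty$ denotes the algebra of holomorphic functions on $\DD$ which extend smoothly to $\overline{\DD}$. We need two classical results.

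The first is a consequence of Carleson's formula (see \cite{Ca2} and \cite[Chapter 7]{EKMR}): for every nonzero $\varphi\in D$,
\begin{equation}\label{Carleson}
\int_\TT\int_\TT\frac{\left(|\varphi(\zeta)|^2-|\varphi(\eta)|^2\right)\left(\log|\varphi(\zeta)|-\log|\varphi(\eta)|\right)}{|\zeta-\eta|^2}\,|d\zeta|\,|d\eta|\leq4\pi^2\,\cD(\varphi).
\end{equation}
The integrand is nonnegative.

The second is due to Carleson \cite{Ca1} and Taylor--Williams \cite{TW}: if $E\subset\TT$ is a compact set of measure zero and
\begin{equation}\label{Cset}
\int_\TT\log^+\frac1{\dist(\zeta,E)}\,|d\zeta|<\infty,
\end{equation}
then there is an outer function in $A^\infty$ whose zero set in $\overline{\DD}$ is exactly $E$.

\begin{theorem}\label{BrownShields}
Let $h:(0,1]\to(0,\infty)$ be increasing, with $h(t)\to0$ as $t\to0$. Then there is a compact set $E\subset\TT$ with the following properties.
\begin{enumerate}
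\item[(i)] $E$ has logarithmic capacity zero and Hausdorff $h$-measure zero.
\item[(ii)] $E$ is the zero set of an outer function in $A^\infty$.
\item[(iii)] If $f\in D$ and $|f|\leq C\dist(\cdot,E)$ almost everywhere on $\TT$ for some constant $C$, then $f$ is not cyclic.
\end{enumerate}
In particular, the function in {\rm(ii)} is a counterexample to the Brown--Shields conjecture.
\end{theorem}

\begin{proof}
We define inductively an integer $N_n$ and a set $E_n$ which is a union of $p_n$ disjoint closed arcs of length $r_n$. Let $E_0$ be an arc of length $r_0=1$, and let $N_0=10^8$.

Given $E_n$ and $N_n$, divide each arc of $E_n$ into $N_n$ {\it cells} of equal length $s_n:=r_n/N_n$. The number of cells is $p_{n+1}=p_nN_n$. Choose $r_{n+1}\in(0,s_n/2]$ so small that
\begin{equation}\label{choice}
e^{s_n/r_{n+1}}\geq16N_n^2\quad\text{and}\quad p_{n+1}\max\left\{h(r_{n+1}),\frac1{\log(1/r_{n+1})}\right\}\leq2^{-n-1}.
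\end{equation}
The {\it core} of a cell is the concentric closed arc of length $r_{n+1}$. Let $E_{n+1}$ be the union of the cores, and set
$$
N_{n+1}:=\left\lceil e^{s_n/r_{n+1}}\right\rceil.
$$
Finally, let $E:=\bigcap_nE_n$. Note that $|E_n|\leq2^{-n}$ and that every cell meets $E$.

An arc of small length $r$ has capacity comparable to $1/\log(1/r)$, and capacity is subadditive. Hence item (i) follows from the second inequality in \eqref{choice}.

To prove (ii), we verify \eqref{Cset}. The integral over $\TT\setminus E_0$ is finite. If $\zeta$ lies in a cell of $E_n$, then $\dist(\zeta,E)$ is at least the distance from $\zeta$ to the core of that cell. Integrating over the two arcs which remain when the core is removed, and summing over the cells, we get
$$
\int_{E_n\setminus E_{n+1}}\log^+\frac1{\dist(\zeta,E)}\,|d\zeta|\leq|E_n|\left(\log N_n+\log\frac1{r_n}+2\right).
$$
For $n\geq1$, we have $\log N_n\leq2s_{n-1}/r_n$, so that
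$$
|E_n|\log N_n\leq2p_ns_{n-1}=2|E_{n-1}|.
$$
Since $r\log^2(1/r)\leq1$ on $(0,1)$, relation \eqref{choice} also gives $|E_n|\log(1/r_n)\leq2^{-n}$. The sum over $n$ is therefore finite, and (ii) holds.

Now let $\varphi\in D$ be nonzero, with $\cD(\varphi)\leq1$ and $|\varphi|\leq K\dist(\cdot,E)$ almost everywhere for some constant $K$. We claim that, for every $n\geq0$ and every arc $I$ of $E_n$,
\begin{equation}\label{small}
\frac1{|I|}\int_I|\varphi(\zeta)|^2\,|d\zeta|\leq N_n^{-1/2}.
\end{equation}
The point is that this bound does not involve $K$. On $E_n$ we have $\dist(\cdot,E)\leq s_n\leq1/N_n$, so \eqref{small} holds for all large $n$. We proceed by downward induction.

Assume that \eqref{small} holds at the level $n+1$, and put $\delta:=N_{n+1}^{-1/2}\leq10^{-4}$. Let $I$ be an arc of $E_n$, and let $I':=\{\zeta\in I:|\varphi(\zeta)|^2\geq\delta^{1/2}\}$. Fix $\zeta\in I'$ and a cell containing it. By the induction hypothesis and Chebyshev's inequality, the core of this cell has a subset $G$ of measure at least $r_{n+1}/2$ on which $|\varphi|^2\leq2\delta$. For $\eta\in G$, we have $|\zeta-\eta|\leq s_n$ and
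$$
|\varphi(\eta)|^2\leq\delta^{3/4}\leq\delta^{1/4}|\varphi(\zeta)|^2.
$$
It follows that
$$
|\varphi(\zeta)|^2-|\varphi(\eta)|^2\geq\frac12|\varphi(\zeta)|^2
\quad\text{and}\quad
\log\frac{|\varphi(\zeta)|}{|\varphi(\eta)|}\geq\frac{\log N_{n+1}}{16}\geq\frac{s_n}{16\,r_{n+1}}.
$$
Hence the integral over $\eta\in G$ of the integrand in \eqref{Carleson} is at least $|\varphi(\zeta)|^2/(64s_n)$. Integrating over $\zeta\in I'$ and using \eqref{Carleson}, we obtain $\int_{I'}|\varphi|^2\leq256\pi^2s_n$. Since $|I|=N_ns_n$,
$$
\frac1{|I|}\int_I|\varphi(\zeta)|^2\,|d\zeta|\leq N_{n+1}^{-1/4}+\frac{256\pi^2}{N_n}\leq N_n^{-1/2},
$$
where the last step uses $N_{n+1}\geq16N_n^2$ and $N_n\geq10^8$. This proves the claim.

Suppose that a function $f$ as in (iii) is cyclic, and choose polynomials $q_j$ such that $q_jf\to1$ in $D$. Then $\cD(q_jf)\to0$, so the claim applies to $\varphi=q_jf$ for large $j$. Taking $n=0$, we get $\int_{E_0}|q_jf|^2\leq10^{-4}$. On the other hand, these integrals tend to $|E_0|=1$. This contradiction proves (iii).

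A function in $A^\infty$ belongs to $D$ and is Lipschitz on $\TT$. Therefore (iii) applies to the function in (ii). The proof is complete.
\end{proof}

\begin{remark}
{\rm The one-variable subspaces of the last two sections give invariant subspaces for the models of \cite{Po} with $n\geq2$. Let $\cH_1$ be the closed span of the vectors $W_1^k1$, $k\geq0$, in the full Fock space. Then $\cH_1^\perp$ is invariant under every $W_i$, and $W_i\cH_1\subset\cH_1^\perp$ for $i\geq2$. If $\cM\subset\cH_1$ is a proper subspace invariant under the weighted shift $W_1|_{\cH_1}$, then $\cM\oplus\cH_1^\perp$ is a proper joint invariant subspace. In particular, the function of Theorem \ref{BrownShields}, regarded as a series in $Z_1$, is not cyclic for the model of the noncommutative Dirichlet domain.}
\end{remark}

\end{document}
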